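\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}

\begin{document}
\title{Local connectivity and rigidity of finitely renormalizable polynomials with neutral periodic points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kozlovski and van Strien proved local connectivity, absence of invariant linefields and quasi-conformal rigidity for finitely renormalizable polynomials without neutral periodic points. We allow arbitrary periodic points. All three results remain true in the presence of parabolic cycles. Each Siegel or Cremer point lies in a periodic continuum, its core, and we reduce all three questions to the cores. For example, a connected Julia set is locally connected if and only if the cores are. We deduce that a finitely renormalizable polynomial is a limit of hyperbolic polynomials if it has no Siegel or Cremer point, or if it is cubic.
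\end{abstract}

\section{Statement of Main Results}

Let $f$ be a complex polynomial of degree $d\ge2$, with filled Julia set $K(f)$ and Julia set $J(f)$. A \emph{renormalization} of $f$ is a polynomial-like restriction of an iterate, of degree at least two, whose filled Julia set $K'$ is connected. Its \emph{period} is the least $s\ge1$ with $f^s(K')=K'$. We call $f$ \emph{finitely renormalizable} if these periods are bounded, and \emph{hyperbolic} if every critical orbit tends to $\infty$ or to an attracting cycle. A periodic point is \emph{neutral} if its multiplier has modulus one. It is then \emph{parabolic} if the multiplier is a root of unity, and \emph{irrationally neutral} (Siegel or Cremer) otherwise. Conjugacies preserve orientation, and `qc' stands for `quasi-conformal'.

Kozlovski and van Strien \cite{KvS} considered finitely renormalizable polynomials \emph{without neutral periodic points}. They proved that puzzle pieces shrink to points, that connected Julia sets are locally connected, and that there are no invariant linefields on the Julia set. From this circle of ideas they also obtained qc rigidity and approximation by hyperbolic polynomials. Here we drop the hypothesis on the periodic points. Some exception has to be made, since a Julia set with a Cremer point is never locally connected \cite[\S18]{Mi}. We show that finitely many continua are responsible for all exceptions.

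These continua are defined as follows. In Subsection~\ref{ss:puzzle} we construct finer and finer puzzles $T_0\subset T_1\subset\cdots$, whose pieces are bounded by external rays, equipotentials and curves in attracting and parabolic basins. The \emph{core} of an irrationally neutral periodic point $x$ is the intersection of the closures of all pieces containing $x$. It is a periodic continuum which contains the Siegel disc of $x$, if there is one. It is not cut by a pair of periodic rays with a common landing point, nor by an iterated preimage of such a pair. Let $Y$ be the union of the finitely many cores, and put
$$\hat Y=\bigcup_{n\ge0}f^{-n}(Y).$$

\begin{theorem}[Local connectivity and absence of linefields]\label{thm:main}
Let $f$ be any finitely renormalizable polynomial.
\begin{enumerate}
\item If $z\in J(f)$ and $\omega(z)\not\subset\hat Y$, then the closed puzzle pieces containing $z$ shrink to $z$.
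\item If $J(f)$ is connected, then it is locally connected if and only if every core is locally connected.
\item There is no invariant linefield on $J(f)\setminus\hat Y$.
\end{enumerate}
In particular, suppose that $f$ has no irrationally neutral cycle, parabolic cycles being allowed. Then puzzle pieces shrink at every point of $J(f)$, the set $J(f)$ is locally connected if it is connected, and it carries no invariant linefield.
\end{theorem}

Without neutral cycles this is due to Yoccoz \cite{Hu} in degree two and to \cite{KvS} in general; see \cite{KL,AKLS} for unicritical maps. The parabolic case is sometimes attributed to \cite{KvS}, for instance in the introduction of \cite{DS}, but it is not covered there. Dezotti and Roesch point out that the construction of a box mapping can break down in this case \cite[discussion of Question 1.7]{DR}, and Drach and Yang \cite{DY} list it as an expected extension. Parabolic points have been treated for geometrically finite maps \cite{TY}, for the boundary of a single Fatou component \cite{RY}, for Cantor Julia sets \cite{YZ,Zh} and for the simple parabolic rational maps of \cite{GGP}.

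The closest result on irrationally neutral cycles is that of Drach and Yang \cite{DY}. They prove local connectivity and rigidity in any degree when the rotation numbers are of bounded type and there are no parabolic cycles. Theorem~\ref{thm:main} complements their work. It needs no arithmetic condition and allows Cremer and parabolic points, but it does not analyse the dynamics inside a core. For box mappings, Drach and Schleicher \cite[Theorem C]{DS} proved that pieces shrink away from renormalizations. Their pieces are compactly nested, and ours in general are not.

\begin{theorem}[Rigidity]\label{thm:rigid}
Let $h\colon\C\to\C$ be a topological conjugacy from a finitely renormalizable polynomial $f$ to a polynomial $\tilde f$. Assume that the restriction of $h$ to each core extends to a qc map of a neighbourhood of that core. (This is vacuous if $f$ has no irrationally neutral cycle.) Then there is a qc conjugacy from $f$ to $\tilde f$ which equals $h$ on $J(f)$.
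\end{theorem}

Here is a case in which enough is known about the cores. The critical points outside the cores are unrestricted, and their orbits may accumulate on the cores.

\begin{corollary}[Unicritical cores]\label{cor:uni}
Let $f$ be finitely renormalizable, and let each core be the filled Julia set of a renormalization with a single critical point. Then $J(f)$ carries no invariant linefield. If these renormalizations are quadratic-like, the following also hold.
\begin{enumerate}
\item If $J(f)$ is connected and the partial quotients of each irrational rotation number satisfy $\log a_n=O(\sqrt n)$, then $J(f)$ is locally connected.
\item If all irrationally neutral cycles are Cremer cycles, then any polynomial topologically conjugate to $f$ is qc conjugate to $f$.
\end{enumerate}
\end{corollary}

The next theorem was proved in \cite{KvS} for polynomials without neutral cycles.

\begin{theorem}[Approximation by hyperbolic polynomials]\label{thm:density}
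Let $f$ be finitely renormalizable.
\begin{enumerate}
\item If $f$ has no irrationally neutral cycle, then it is a limit of hyperbolic polynomials of the same degree. These can be taken with connected Julia set when $J(f)$ is connected.
\item If $f$ is cubic, then it is a limit of hyperbolic cubic polynomials, whatever its periodic points are.
\end{enumerate}
\end{theorem}

We do not know whether a general core can carry an invariant linefield, or whether part 2 of Theorem~\ref{thm:density} holds for $d\ge4$. Nor do we decide which Siegel cores are locally connected; Theorem~\ref{thm:main} reduces \cite[Question 1.7]{DR} to that problem.

All these theorems follow from one statement about arbitrary polynomials. To formulate it, let $\B$ be the union of the open basins of $\infty$ and of the attracting and parabolic cycles.

\begin{definition}[Puzzles]
A closed set $T\subset\C$ with $f(T)\subset T$ is a \emph{puzzle} if
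\begin{enumerate}
\item $\C\setminus T$ has finitely many components, all bounded Jordan domains;
\item every orbit in $\B$ enters the interior of $T$;
\item $A=T\setminus\B$ is finite, and its cycles are repelling or parabolic.
\end{enumerate}
The components of $\C\setminus f^{-n}(T)$ are the \emph{pieces of depth $n$}. The points of $\bigcup_n f^{-n}(A)$ are the \emph{vertices}.
\end{definition}

\begin{definition}[Nests]
A \emph{nest} $e$ is a sequence of pieces $P_0(e)\supset P_1(e)\supset\cdots$ with $P_n(e)$ of depth $n$. We say that these pieces \emph{contain} $e$. The \emph{impression} of $e$ is $X(e)=\bigcap_n\overline{P_n(e)}$. With the product topology the nests form a compact space, on which $f$ induces a continuous map $\sigma$ by $P_n(\sigma e)=f(P_{n+1}(e))$. We write $\omega(e)$ for the limit set of $e$ under $\sigma$.

A nest is \emph{critical} if all its pieces contain a critical point. A \emph{critical cycle} is a periodic orbit of $\sigma$ containing a critical nest. A nest is \emph{trapped} if it is eventually mapped into a critical cycle.
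\end{definition}

\begin{definition}[Conical points]
A point $z\in J(f)$ is \emph{conical} if there are a disc $D=B(w,r)$ and times $k_i\to\infty$ such that $f^{k_i}(z)\to w$ and $f^{k_i}$ has bounded degree on the component of $f^{-k_i}(D)$ containing $z$.
\end{definition}

\begin{definition}[Box mappings]
We only need the following special case of the notion in \cite{KvS}. Let $V$ be an analytic Jordan disc, and let $U\Subset V$ be a finite union of analytic Jordan discs with disjoint closures. A \emph{box mapping} is a holomorphic map $F\colon U\to V$ which is proper on each component of $U$ and whose critical points all lie in $K(F)=\bigcap_nF^{-n}(V)$. It is \emph{non-renormalizable} if no periodic component of $K(F)$ contains a critical point.
\end{definition}

\begin{theorem}[Dichotomy for nests]\label{thm:nests}
Let $T$ be a puzzle for any polynomial $f$ of degree $d\ge2$. There are finitely many non-renormalizable box mappings $F_i$, whose branches are iterates of $f$, such that for every nest $e$ which is not trapped:
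\begin{enumerate}
\item either each point of $X(e)\cap J(f)$ is a vertex or conical, or an iterate of $f$ maps $X(e)$ into some $K(F_i)$;
\item $X(e)$ is a point, unless all nests in $\omega(e)$ are trapped.
\end{enumerate}
\end{theorem}

The strategy is to give up the search for one box mapping containing all critical points. A box mapping is needed only when $\omega(e)$ is an infinite minimal set. Such a set stays away from all vertices, in particular from the parabolic points, and there we use the complex bounds of \cite{KvS} as a black box. Every other untrapped nest reaches depth zero with bounded degree. It may arrive close to a vertex, where the annuli between pieces degenerate. In that case we follow the orbit until it has left the vertex.

The paper is arranged as follows. In Sections~\ref{sec:lc}--\ref{sec:pert} we derive the other results from Theorem~\ref{thm:nests}. That theorem is proved in Section~\ref{sec:pullback}, which relies only on Subsection~\ref{ss:quoted}.

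\section{Local connectivity and absence of linefields (Theorem~\ref{thm:nests} implies Theorem~\ref{thm:main})}\label{sec:lc}

\subsection{Quoted results and elementary facts}\label{ss:quoted}

A \emph{continuum} has more than one point, and it is \emph{full} if its complement is connected. When $K(f)$ is disconnected, external rays include the one-sided limits of smooth rays. We use the following results.

\begin{description}
\item[(Q1)] \cite[\S18]{Mi}, \cite{LP}. Let $a$ be a repelling or parabolic periodic point whose component in $K(f)$ is not a point. Then the set of external rays landing at $a$ is finite and non-empty, and these rays are periodic.

\item[(Q2)] \cite[Theorem 7.5.2]{BFMOT}. Let $X$ be a full continuum with $f^s(X)=X$. Then $X$ contains an $f^s$-invariant parabolic domain, or a fixed point of $f^s$ which is neither repelling nor parabolic, or a repelling or parabolic fixed point of $f^s$ whose rays are not fixed by $f^s$.

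\item[(Q3)] \cite[Theorem B]{BOPT}. Let $X=f^s(X)$ be a full continuum which is a component of $f^{-s}(X)$ and contains the immediate basin of each attracting or parabolic periodic point in $X$. Then $X$ is the filled Julia set of a polynomial-like restriction of $f^s$.

\item[(Q4)] \cite{ST}. Let $\psi\colon W\to D$ be a proper holomorphic map of degree at most $N$ between simply connected hyperbolic domains. If $C\subset D$ has hyperbolic diameter at most $t$, then the components of $\psi^{-1}(C)$ have hyperbolic diameter at most $\theta_N(t)<\infty$, where $\theta_N(t)\to0$ as $t\to0$.

\item[(Q5)] \cite{KvS}, \cite[Theorem 6.1]{CDKvS}. Let $F\colon U\to V$ be a non-renormalizable box mapping induced by a polynomial. Then $K(F)$ is totally disconnected and carries no invariant linefield. Let $\tilde F\colon\tilde U\to\tilde V$ be a second such map. Let $H\colon\overline V\to\overline{\tilde V}$ be qc, with $H(U)=\tilde U$ and $H\circ F=\tilde F\circ H$ on $\partial U$. If $F$ and $\tilde F$ are combinatorially equivalent with respect to $H$, then $H|\overline V\setminus U$ extends to a qc conjugacy.
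\end{description}
In (Q5), combinatorial equivalence means that the correspondence of puzzle pieces obtained by lifting $H$ matches up the pieces visited by the critical orbits. Our box mappings have finitely many, compactly contained, branches, so they are dynamically natural in the sense of \cite{CDKvS}.

The following facts hold for any puzzle.

\begin{description}
\item[(N1)] Pieces are nested or disjoint, and by the maximum principle they are Jordan domains. The map $f\colon\overline{P_{n+1}(e)}\to\overline{P_n(\sigma e)}$ is a branched covering of closed discs. So $X(e)$ is a point or a full continuum, and $f(X(e))=X(\sigma e)$. Also $X(e)\cap\B=\emptyset$. A Fatou component outside $\B$ lies in one piece of each depth, so $\partial X(e)\subset J(f)$.

\item[(N2)] A point $z\notin\B$ which is not a vertex lies in one piece of each depth, and in only one impression. We call the corresponding nest the \emph{nest of $z$}. If $X(e)\subset P_n(e)$, for example if $X(e)$ contains no vertex, then $P_m(e)\Subset P_n(e)$ for large $m$.

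\item[(N3)] The number of closed pieces of depth $n$ containing a vertex $b$ is at most the local degree of $f^n$ at $b$ times the number of closed pieces of depth $0$ containing $f^n(b)$. This is bounded in $n$, so $b$ lies in finitely many impressions. As $b$ is preperiodic, a nest whose impression contains a vertex is preperiodic.
\end{description}

\subsection{Puzzle construction for polynomials with neutral periodic points}\label{ss:puzzle}

For each bounded periodic component $\Omega$ of $\B$ we first define a closed connected set $T_\Omega\subset\overline\Omega$. It will meet $\partial\Omega$ in finitely many points, and in at least two.

\textbf{Case 1: an attracting cycle.} Pull back small discs around the cycle until they contain all critical points of the immediate basin. This gives closed Jordan discs $D_\Omega\subset\Omega$ with $f(D_\Omega)\subset\operatorname{int}D_{f(\Omega)}$. Over the complement of these discs $f$ is a covering of annuli, and it is topologically conjugate there to power maps of round annuli. The radii define disjoint \emph{internal rays} starting on $\partial D_\Omega$. As for external rays \cite[\S18]{Mi}, a periodic internal ray lands at a repelling or parabolic periodic point, and periodic rays with a common landing point have the same period. Choose two cycles of internal rays with different periods. Let $T_\Omega$ be the union of $D_\Omega$ with the closures of the chosen rays in $\Omega$.

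\textbf{Case 2: a cycle of parabolic components.} Take a forward invariant union of Jordan petals, one in each $\Omega$, which are right half-planes in Fatou coordinates. Let $T_\Omega$ be the closure of that component of its $n$-th preimage which contains the petal in $\Omega$. This is a closed Jordan disc. For large $n$ the map $f^n$ has degree at least two on it, so it contains at least two preimages of the parabolic cycle.

Let $T_0$ be the union of the closed exterior of a large equipotential, all the sets $T_\Omega$, and all external rays landing on the finite sets $T_\Omega\cap\partial\Omega$. To obtain $T_j$, consider the repelling periodic points of period at most $j$ whose component in $K(f)$ is not a point and at which at least two rays land. Add these points and all their rays to $T_0$.

\begin{lemma}
Each $T_j$ is a puzzle.
\end{lemma}
\begin{proof}
Only condition 1 needs an argument. Rays can meet only if $K(f)$ is disconnected. Two rays which separate on their way down enter different components of a sublevel set of the Green function. Hence two rays intersect in a connected set, and two rays which meet and land on the same component of $K(f)$ have a common tail. By (Q1), $T_j\cup\{\infty\}$ is therefore a finite graph together with some of its faces.

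By construction each point of $T_j$ lies on a Jordan curve in $T_j\cup\{\infty\}$ through $\infty$. For the rays and the sets $T_\Omega$, this curve consists of two disjoint rays which land together or are joined in some $T_\Omega$. So $T_j\cup\{\infty\}$ is connected and has no cut point, and its complementary components are Jordan domains.
\end{proof}

\subsection{How to isolate the cores}

\begin{lemma}\label{lem:component}
Let $p$ be a nest of period $s$ and $X=X(p)$. If no impression in the cycle of $p$ contains a vertex which is a critical point, then $X$ is a component of $f^{-s}(X)$.
\end{lemma}
\begin{proof}
Fix $n$ so large that the degree of $f^s\colon P_{m+s}(p)\to P_m(p)$ is constant for $m\ge n$. Then $f^{-s}(X)\cap\overline{P_{n+s}(p)}=X$. Let $y\in X$. Either $y\in P_{n+s}(p)$, or $y$ is a vertex and $f^s$ is injective near $y$. In both cases, by (N1), a point near $y$ which $f^s$ maps into $\overline{P_n(p)}$ lies in $\overline{P_{n+s}(p)}$. So $X$ is open and closed in $f^{-s}(X)$.
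\end{proof}

\begin{lemma}\label{lem:periods}
If $f$ is finitely renormalizable, then the periods of the critical cycles of $T_j$ are bounded independently of $j$.
\end{lemma}
\begin{proof}
Consider the finitely many cycles of $f$ in $J(f)$ which are parabolic or lie on a critical orbit. If such a cycle consists of vertices, then the germ of $T_j$ along it is independent of $j$ for large $j$. By (N3), the number of nests whose impression meets it is then bounded in $j$, and so are their periods. Hence the impressions in a critical cycle of large period $s$ contain no parabolic point and no critical vertex. One of them, $X$, contains a critical point. It is not a point, because it is periodic and disjoint from $\B$. By Lemma~\ref{lem:component} and (Q3), it is the filled Julia set of a renormalization, which has period $s$ by (N2).
\end{proof}

Apart from the end of Section~\ref{sec:pert}, we use finite renormalizability only through the conclusion of this lemma. This corresponds to the way the hypothesis is phrased in \cite{KvS}.

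\begin{proposition}\label{prop:cores}
Let $f$ be finitely renormalizable. For large $j$, the impressions of the nests in the critical cycles of $T_j$ are exactly the cores. A core of period $s$ contains an irrationally neutral fixed point of $f^s$.
\end{proposition}
\begin{proof}
The nest of an irrationally neutral periodic point $x$ belongs to a critical cycle. Otherwise its pieces would shrink to $x$ by Theorem~\ref{thm:nests}, and $x$ would be repelling by the Schwarz lemma.

If the $T_{j+1}$-nest of a point is periodic, so is its $T_j$-nest. So for large $j$ every critical cycle contains the nest of a critical point $c$ whose $T_j$-nest $p_j$ is periodic for all $j$. The period of $p_j$ is non-decreasing, hence eventually equal to some $s$. The degree of $g=f^s$ on the deep pieces of $p_j$ is then non-increasing, hence eventually constant. From now on let $j$ be that large.

\textbf{Step 1: $X(p_j)$ is independent of $j$.} Let $j'>j$, write $P_n=P_n(p_j)$ and $P'_n=P_n(p_{j'})$, and suppose that $X(p_j)\ne X(p_{j'})$. For large $n$ there is a continuum $L\subset X(p_j)\setminus\overline{P'_n}$. Consider $g^k\colon\overline{P_{n+ks}}\to\overline{P_n}$. Since the degrees for $j$ and $j'$ agree, the preimage of $\overline{P'_n}$ is $\overline{P'_{n+ks}}$, and all branch values lie in $P'_n$. In particular $g^k(L)$ misses $\overline{P'_n}$.

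The disc $\overline{P'_n}$ either meets $\partial P_n$ or is joined to it by an arc of an external ray, and $g^k(L)\subset K(f)$ misses such an arc. So $g^k(L)$ lies in a simply connected part of $\overline{P_n}$ without branch values. Thus $g^k|L$ is injective for every $k$.

All vertices of $T_{j'}$ are eventually mapped into one finite forward invariant set, so $L$ contains only finitely many of them. Hence a subcontinuum of $L$ contains none, and it lies in the impression of a single $T_{j'}$-nest $e$. The nests $\sigma^{ks}e$ refine $p_j$ and are not contained in $P'_n$. Therefore $\omega(e)$ refines the cycle of $p_j$ and misses the cycle of $p_{j'}$. By the equality of degrees, the latter is the only critical cycle refining the former. So no nest in $\omega(e)$ is trapped, and $X(e)$ is a point by Theorem~\ref{thm:nests}. This is a contradiction.

\textbf{Step 2: $X=X(p_j)$ is a core.} As before, $X$ is a full continuum disjoint from $\B$. By (Q2) it contains a fixed point $x$ of $g$ which is irrationally neutral or whose rays are not fixed by $g$. In the first case $X$ is the core of $x$, by Step 1. In the second case all rays landing at $x$ belong to $T_j$ once $j\ge s$. All pieces $P_n$ then have $x$ on their boundary and lie in one wedge between these rays. Near $x$ the map $g$ sends this wedge to a different one, which contradicts $g(P_{n+s})=P_n$.
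\end{proof}

For finitely renormalizable $f$ we now fix $T=T_j$ as in this proposition. The puzzle pieces in Theorem~\ref{thm:main} are the pieces of $T$.

\subsection{Shrinking of pieces and absence of linefields}

\begin{lemma}\label{lem:conical}
Let $z$ be a conical point.
\begin{enumerate}
\item It is not a Lebesgue density point of $J(f)$.
\item If $X\ni z$ is connected and $\diam f^k(X)\to0$, then $X=\{z\}$.
\item If a homeomorphism $h$ of $\C$ conjugates $f$ to a polynomial, then
\begin{equation}\label{eq:shape}
\liminf_{r\to0}\frac{(\diam h(B(z,r)))^2}{\area h(B(z,r))}<\infty .
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
Take $B(w,r)$ and $k_i$ from the definition, and let $W_i(t)$ be the component of $f^{-k_i}(B(w,tr))$ containing $z$. We use (Q4) together with the Schwarz and Koebe lemmas. For large $i$, the set $W_i(1/2)$ contains a round disc $B_i$ centred at $z$ of comparable diameter, and $B_i\supset W_i(t)$ for some fixed $t>0$. The radii tend to zero, because $f^{k_i}$ is bounded on $B_i$ and $z\in\partial K(f)$. This gives 2. The disc $B(w,tr)$ contains a disc in the basin of $\infty$, whose pullback fills a definite proportion of $B_i$. This gives 1. Finally $h(W_i(t))\subset h(B_i)\subset h(W_i(1/2))$. The outer two sets are pullbacks of fixed sets under a holomorphic map $h(W_i(1))\to h(B(w,r))$ of bounded degree, so the same estimates give 3.
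\end{proof}

\begin{proof}[Proof of parts 1 and 3 of Theorem~\ref{thm:main}]
If $z\in X(e)$, then $\omega(z)$ is covered by the impressions of the nests in $\omega(e)$. So if $\omega(z)\not\subset\hat Y$, one of these nests is not trapped, and $X(e)=\{z\}$. By compactness of the space of nests, this proves part 1.

By Theorem~\ref{thm:nests}, each point of $J(f)\setminus\hat Y$ is a vertex, is conical, or is mapped into some $K(F_i)$. Vertices and conical points have zero area. So an invariant linefield on $J(f)\setminus\hat Y$ would give one on some $K(F_i)$, contrary to (Q5).
\end{proof}

\subsection{Locally connected cores}

Assume that $J(f)$ is connected. Let $X=X(p)$ be a core of period $s$ and let $g=f^s$. Fix $n$ so large that $g\colon P_{n+s}(p)\setminus X\to P_n(p)\setminus X$ is an unbranched covering.

If $X$ contains a vertex, put $R=\emptyset$. Otherwise $X$ is the filled Julia set of a renormalization by (N2), so it contains a repelling cycle of $g$; let $R$ be the union of the rays landing on that cycle. The components of
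$$P_{n+ks}(p)\setminus\bigl(X\cup g^{-k}(R)\bigr)$$
are the \emph{sectors of level $k$}. They are simply connected and finite in number. A sector of level $k+1$ lies in one of level $k$, and $g$ maps it conformally onto one of level $k$.

\begin{lemma}\label{lem:sectors}
If $X$ is locally connected, then the diameters of the sectors tend to zero with their level.
\end{lemma}
\begin{proof}
The Riemann map $\psi\colon\C\setminus\overline\D\to\C\setminus X$ extends continuously to the unit circle. In this coordinate each sector is bounded by a crosscut and an arc of the circle, its \emph{base}. By reflection, $g$ induces conformal maps $E$ between the sectors doubled across their bases.

Call an intersection of nested bases of all levels a \emph{gap} if it is not a point. Distinct gaps have disjoint interiors, and $E$ maps gaps homeomorphically onto gaps. If the lemma fails, some nested sequence of sectors does not shrink. By continuity of $\psi$ there is then a gap $I$.

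Since $\psi$ is not constant on any arc, we can choose $x$ in the interior of $I$ with $\psi(x)$ not preperiodic. The endpoints of the bases of level $0$ correspond to finitely many points which fall on repelling or parabolic cycles. The orbit of $\psi(x)\in J(f)$ cannot converge to such a cycle. Hence some subsequence $E^{k_i}(x)$ converges to an interior point $x_*$ of a base of level $0$.

The doubled sector of level $k$ around $x$ lies in a neighbourhood of the circle whose width tends to zero. So the hyperbolic distance in it from $x$ to the ends of $I$ tends to infinity. Applying $E^{k_i}$, we see that for large $i$ the gap $E^{k_i}(I)$ contains a neighbourhood of $x_*$. These gaps therefore coincide, and form a periodic gap $I_*$, say of least period $m$.

The map $E^m$ is increasing on $I_*$, so the $E^m$-orbit of $E^{k_i}(x)$ converges to a fixed point, which must be $x_*$. But $E^m$ maps a doubled sector of level $m$ conformally onto a strictly larger one of level $0$, so $x_*$ is repelling by the Schwarz lemma. Thus the orbit of $x$ lands on $x_*$, contrary to the choice of $x$.
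\end{proof}

\begin{proof}[Proof of part 2 of Theorem~\ref{thm:main}]
If a locally connected continuum is the boundary of a plane domain, then all its subcontinua are locally connected \cite[Chapters V and VI]{Wh}. So if $J(f)$ is locally connected, the boundaries of the cores are too, and hence so are the cores.

Conversely, let all cores be locally connected. We claim that $X(e)$ is a point for every untrapped nest $e$. By Theorem~\ref{thm:nests} and (Q5), we may assume that all nests in $\omega(e)$ are trapped, so that $e$ is not preperiodic, and that the points of $X(e)\cap J(f)$ are conical. Suppose that $\sigma^{k_i}e\to e'$, where $p=\sigma^je'$ lies in a critical cycle. The sets $X(\sigma^{k_i+j}e)$ contain no vertex, so they miss $X(p)$. They therefore lie in sectors whose level tends to infinity. Their diameters tend to zero, and so do those of $X(\sigma^{k_i}e)$. Thus $\diam f^k(X(e))\to0$, and Lemma~\ref{lem:conical} proves the claim.

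Fix an angle $\theta$. Let $S_\eta$ be the set of escaping points with potential less than $\eta$ and external angle in $(\theta,\theta+\eta)$. For each $n$, this connected set misses $f^{-n}(T)$ once $\eta$ is small, so the sets $S_\eta$ determine a nest. If it is not trapped, then $\diam S_\eta\to0$ by the claim. If it is trapped, a fixed iterate maps $S_\eta$ into sectors whose level tends to infinity, and again $\diam S_\eta\to0$. The same holds for angles in $(\theta-\eta,\theta)$. So every prime end of $\C\setminus K(f)$ has a one-point impression, and $J(f)$ is locally connected.
\end{proof}

\section{QC-conjugacies on attracting and parabolic basins}

\begin{lemma}\label{lem:basins}
Let $h\colon\C\to\C$ be a topological conjugacy between polynomials $f$ and $\tilde f$. Then there is a topological conjugacy $h_0$ which is qc on $\B$ and equals $h$ outside $\B$.
\end{lemma}

For attracting basins the argument is essentially the one in \cite{KvS}. Parabolic basins need a second step, because their quotients are not compact.

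\begin{proof}
\textbf{Step 1.} The map $h$ sends each basin to a basin of the same kind. We deform it there through conjugacies, keeping it unchanged on the critical orbits.

For an attracting cycle with non-zero multiplier, $h$ induces a homeomorphism of the quotient tori. Make it a diffeomorphism by a $C^0$-small isotopy relative to the finitely many points which represent critical orbits. For a cycle of parabolic petals do the same on the quotient cylinder $\C/\Z$. Here we use an isotopy with compact support, which makes the map a diffeomorphism near $\{|\operatorname{Im}w|\le H\}$, where $H$ is large.

Near a super-attracting periodic point, $\infty$ included, $h$ preserves the fibres of all iterates. So in B\"ottcher coordinates it has the form $(r,\theta)\mapsto(Z(r),\theta+\tau(r))$. On a fundamental interval of radii, deform $Z$ and $\tau$ slightly to piecewise linear functions. Keep their values at the endpoints and at the radii of critical orbits, and extend by the dynamics.

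These isotopies lift to the whole basins. Let $h_1$ be the resulting map, with $h_1=h$ outside $\B$. If $z\in\B$ is near $J(f)$, its track under the isotopy is the lift, by an iterate of $\tilde f$, of a path of bounded hyperbolic diameter in a disc $D$ in the Fatou set. We can take $D$ to be either a wandering disc, or a small neighbourhood of an attracting periodic point which the orbit enters from a non-periodic preimage of $D$. In both cases the successive pullbacks of $D$ are disjoint, so the degree is at most $2^{d-1}$. By (Q4) and the Koebe lemma,
$$|h_1(z)-h(z)|\le C\dist(h(z),J(\tilde f)).$$
Hence $h_1$ is a homeomorphism of $\C$.

\textbf{Step 2.} On the half-cylinders $\{\pm\operatorname{Im}w>H\}$, replace the induced maps by qc maps with the same images and boundary values. For large $H$ these half-cylinders contain no critical orbit. They are the quotients of periodic Jordan domains whose closures meet $J(f)$ only at a parabolic point. Let $O_1,O_2,\dots$ be these domains and the components of their iterated preimages. Each $\overline{O_k}$ is a closed Jordan disc meeting $J(f)$ in one point.

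The new maps lift to homeomorphisms $h_0\colon\overline{O_k}\to h_1(\overline{O_k})$ which equal $h_1$ on $\partial O_k$ and are $K$-qc, with $K$ independent of $k$. Put $h_0=h_1$ outside $O=\bigcup O_k$. Then $h_0$ is a bijective conjugacy, qc on $\B$, and it remains to prove continuity at a point $z\notin O$.

Let $\ell(r)$ be the length of $h_0(O\cap\partial B(z,r))$. By the Cauchy--Schwarz inequality,
$$\int_\rho^{\sqrt\rho}\ell(r)^2\,\frac{dr}r\le2\pi K\area K(\tilde f).$$
So for small $\rho$ there is $r\in(\rho,\sqrt\rho)$ with $\ell(r)$ small. The circle $\partial B(z,r)$ is not contained in any $O_k$, because $O_k$ is simply connected and $z\notin O_k$. Hence each component of $O\cap\partial B(z,r)$ ends at a point where $h_0=h_1$. It follows that $h_0$ is close to $h_1(z)$ on the boundary of $O_k\cap B(z,r)$, uniformly in $k$. As $h_0|\overline{O_k}$ is a homeomorphism, the same is true on $O_k\cap B(z,r)$ itself, and so on $B(z,r)$.
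\end{proof}

\section{Rigidity (Theorem~\ref{thm:nests} implies Theorem~\ref{thm:rigid})}

We need a variant of the criterion of Heinonen and Koskela \cite{HK}; compare the appendix of \cite{KSS}.

\begin{lemma}[QC criterion]\label{lem:qc}
Let $h$ be an orientation preserving homeomorphism of $\C$, and let $\C$ be partitioned into Borel sets $N,E_1,E_2,\dots$. Assume that on each $E_j$ the map $h$ agrees with a $K$-qc map $\phi_j$ defined near $E_j$. Assume also that $N$ has zero area and that \eqref{eq:shape} holds at all but countably many $z\in N$. Then $h$ is $K$-qc.
\end{lemma}
\begin{proof}
Let $N_M$ be the set of $z\in N$ with $|z|<M$ where the lower limit in \eqref{eq:shape} is less than $M$. By the Besicovitch theorem, for each $\eps>0$ we can cover $N_M$ by discs $B_i$ with universally bounded overlap, $\sum\area B_i<\eps$ and $(\diam h(B_i))^2\le M\area h(B_i)$. If $L_y$ is the horizontal line at height $y$, then
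$$\int\sum_{B_i\cap L_y\ne\emptyset}\diam h(B_i)\,dy=\sum_i\diam B_i\,\diam h(B_i)\le C(M)\sqrt\eps .$$
Therefore $h(N\cap L_y)$ has zero length (one-dimensional Hausdorff measure) for almost every $y$.

Put $\rho=\|D\phi_j\|$ on $E_j$. For every disc $B$ we have $\int_B\rho^2\le K\area h(B)$. On almost every $L_y$ all the maps $\phi_j$ are locally absolutely continuous. For a segment $[a,b]$ of such a line,
$$|h(a)-h(b)|\le\sum_j\operatorname{length}\phi_j([a,b]\cap E_j)\le\int_{[a,b]}\rho .$$
The same holds for vertical lines, so $h\in W^{1,2}_{\rm loc}$. Its derivative equals $D\phi_j$ almost everywhere on $E_j$, so $h$ is $K$-qc.
\end{proof}

\begin{lemma}\label{lem:boxconj}
Let $h$ be a topological conjugacy between polynomials $f$ and $\tilde f$, and let $F\colon U\to V$ be one of the maps $F_i$. Then $h|K(F)$ extends to a qc map of $V$.
\end{lemma}
\begin{proof}
Let $\tilde F=h\circ F\circ h^{-1}$. Choose an analytic Jordan disc $\tilde V$ with $h(\overline U)\subset\tilde V\Subset h(V)$, and put $\tilde U=\tilde F^{-1}(\tilde V)$. Then $\tilde F\colon\tilde U\to\tilde V$ is a non-renormalizable box mapping.

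Deform $h$, away from $\overline U$, until it maps $\partial V$ diffeomorphically onto $\partial\tilde V$. Lift this isotopy to $\overline U$ by $F$ and $\tilde F$. Extend the isotopies on $\partial V$ and $\overline U$ over $V\setminus\overline U$, and smooth the final map there. We get a homeomorphism $H\colon\overline V\to\overline{\tilde V}$ which is a diffeomorphism on $\overline V\setminus U$. It is isotopic to $h$ relative to $K(F)$, through maps which are equivariant on $\partial U$.

The critical orbits lie in $K(F)$, so all successive lifts of $H$ exist and agree with $h$ on $K(F)$. Thus $F$ and $\tilde F$ are combinatorially equivalent with respect to $H$, which we may also smooth in $U$ relative to the critical points. By uniqueness of lifts, the qc conjugacy given by (Q5) equals the $n$-th lift of $H$ outside $F^{-n}(U)$. Since $K(F)$ is totally disconnected, this conjugacy equals $h$ on $K(F)$.
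\end{proof}

\begin{proposition}\label{prop:qc}
Let $h$ be as in Theorem~\ref{thm:rigid}. If $h$ is qc on $\B$, then it is qc on $\C$.
\end{proposition}
\begin{proof}
Let $E$ be a core or one of the sets $K(F_i)$. On $E$ the map $h$ agrees with a qc map $\phi$. Near each point which is not critical for $f^n$, it therefore agrees on $f^{-n}(E)$ with a branch of $\tilde f^{-n}\circ\phi\circ f^n$. There are finitely many sets $E$, so these maps are uniformly qc. By Theorem~\ref{thm:nests}, a point outside $\B$ and outside all the sets $f^{-n}(E)$ is a vertex or conical. Now apply Lemmas~\ref{lem:conical} and~\ref{lem:qc}.
\end{proof}

Theorem~\ref{thm:rigid} follows by applying this proposition to the map $h_0$ of Lemma~\ref{lem:basins}.

\begin{proof}[Proof of Corollary~\ref{cor:uni}]
By Theorem~\ref{thm:main}, an invariant linefield would give one on some core. By straightening \cite{DH} it would give one on the Julia set of a map $z^k+c$ with a neutral cycle. Integrating multiples of this linefield yields an open set of parameters $c$ with a neutral cycle of a fixed period, which is impossible.

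In the quadratic-like case, Proposition~\ref{prop:cores} shows that each core straightens to the filled Julia set of $e^{2\pi i\theta}z+z^2$. So part 1 follows from Theorem~\ref{thm:main} and the theorem of Petersen and Zakeri \cite{PZ}, that this set is locally connected when $\log a_n=O(\sqrt n)$.

For part 2, let $h$ be a topological conjugacy and $X$ a core. By Na\u{\i}shul's theorem \cite{Na}, $h$ preserves $\theta$. So the quadratic-like maps on $X$ and $h(X)$ are conjugate by a qc map $\phi$. The map $\phi^{-1}\circ h$ induces an orientation preserving homeomorphism of the prime ends of $X$ which commutes with angle doubling, and this must be the identity. Hence $h=\phi$ at the accessible points of $X$. These are dense in $X$, which has no interior, so Theorem~\ref{thm:rigid} applies.
\end{proof}

\section{Robustness of puzzles}\label{sec:robust}

In this section $f$ is finitely renormalizable and has no irrationally neutral cycle. Then $T$ has no critical cycle. By Theorem~\ref{thm:nests} and compactness, the diameters of the pieces tend to zero with their depth.

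Call a critical point \emph{free} if its orbit never enters $T$, and let $c_1,\dots,c_k$ be the free critical points, listed with multiplicity. Replacing $T$ by an iterated preimage, we may assume that all other critical points lie in $T$. We work in the space $\C^{d-1}$ of monic centred polynomials $g$ with marked critical points $c_1(g),\dots,c_{d-1}(g)$.

\begin{lemma}\label{lem:motion}
There is a germ of an analytic set $\Lambda$ at $f$, of dimension at least $k$, with the following property. For each $l$ and all $g\in\Lambda$ near $f$ there is an embedding $h_g\colon f^{-l}(T)\to\C$, continuous in $g$, with $h_f=\mathrm{id}$ and $h_g\circ f=g\circ h_g$. It is conformal on $\operatorname{int}T$, is tangent to the identity at $\infty$, and sends $c_i$ to $c_i(g)$ for $i>k$. The parabolic cycles of $f$ persist in $\Lambda$, with the same multipliers and numbers of petals.
\end{lemma}
\begin{proof}
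We impose one equation for each critical point which is not free. The first equations concern the cycles.
\begin{itemize}
\item A periodic critical point stays on the continuation of its cycle.
\item An attracting cycle with non-zero multiplier keeps its multiplier.
\item A parabolic cycle with $\nu$ cycles of petals keeps its multiplier and its number of petals. This takes $\nu$ equations: one for the multiplier, and $\nu-1$ for the vanishing of resonant coefficients in the normal form.
\end{itemize}
On the resulting analytic set the B\"ottcher, K\oe nigs and attracting Fatou coordinates depend holomorphically on $g$. Each cycle of the second kind, and each cycle of petals, attracts a critical point with infinite orbit. Choose one, and normalize the coordinate so that it is independent of $g$ along this orbit. For each remaining critical point in $\B$, require that the coordinate of a fixed high iterate be independent of $g$. For each critical vertex, require that a fixed high iterate stay on the continuation of its cycle. Altogether we have $d-1-k$ equations, and they define $\Lambda$.

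The coordinates define $h_g$ near $\infty$, near one point of each attracting cycle and on one closed petal from each cycle of petals. It is also defined at the periodic vertices. We extend it by pulling back finitely many times. This is possible at a critical point $y$ for the following reason. Inductively, all critical points of $g$ near $y$ have the same image $h_g(f(y))$. By the Riemann--Hurwitz formula they coincide, and this point is the only preimage of $h_g(f(y))$ near $y$. The free critical values cause no problem for $g$ near $f$.

This defines $h_g$ except on the tails of finitely many external and internal rays. On a periodic tail we pull back a fundamental arc by the local inverse branch at the landing point. Linearizing neighbourhoods and repelling petals persist in $\Lambda$, so the new tail lands and depends continuously on $g$. The map $h_g$ stays injective. Indeed, two points with the same image are close to each other, and if they lie near a periodic vertex, we can iterate them injectively until they reach the part where $h_g$ was already defined. The remaining tails are obtained by finitely many further pullbacks.
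\end{proof}

Let $W$ be the intersection of $\Lambda$ with a small closed ball around $f$; it is compact and locally path connected. Write $T_g=h_g(T)$, and let $W_n$ be the component containing $f$ of
$$\{g\in W:\ g^n(c_i(g))\notin T_g\ \text{ for }i=1,\dots,k\}.$$

\begin{proposition}\label{prop:isolated}
$\bigcap_nW_n=\{f\}$.
\end{proposition}
\begin{proof}
Let $g\in\bigcap_nW_n$. Along a path in $W_n$ from $f$ to $g$, the motion of $T$ lifts to an equivariant isotopy from $f^{-n}(T)$ to $g^{-n}(T_g)$. At each depth there are only finitely many possible lifts. So by a diagonal argument we can choose the resulting homeomorphisms to extend each other.

They give a correspondence of pieces which respects inclusions, images and degrees. Hence $g$ has no critical cycle of nests. By the Schwarz lemma every cycle of $g$ outside $T_g$ is then repelling. So $T_g$ is a puzzle for $g$, and by Theorem~\ref{thm:nests} its pieces shrink as well.

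It follows that our homeomorphisms extend to a topological conjugacy $h\colon\C\to\C$, which is conformal on $\B$. It is qc by Proposition~\ref{prop:qc}, and conformal by part 3 of Theorem~\ref{thm:main}. It is tangent to the identity at $\infty$ and both polynomials are centred, so $g=f$.
\end{proof}

\section{Perturbations to hyperbolic polynomials (Theorem~\ref{thm:nests} implies Theorem~\ref{thm:density})}\label{sec:pert}

\begin{proof}[Proof of part 1]
As in \cite{KvS}, we use rigidity to create critical relations. We keep the notation of Section~\ref{sec:robust}.

\textbf{Step 1: making the free critical points preperiodic.} Assume that $k\ge1$. The orbit of a free critical point $c_i$ cannot converge to a repelling or parabolic cycle, so it has an accumulation point in $J(f)\setminus T$. Hence there are $\rho>0$, a depth $l$, repelling periodic points $\beta_i$ and pieces $Q_i\subset B(\beta_i,\rho/2)$ of depth $l$, such that $B(\beta_i,2\rho)\cap T=\emptyset$ and $c_i$ visits $Q_i$ infinitely often. Take $W$ so small that for $g\in W$ the closed disc of radius $\rho$ around $\beta_i(g)$ contains the continuation of $Q_i$ and misses $T_g$.

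Choose times $n_i$ with $f^{n_i}(c_i)\in Q_i$, and define
$$\Psi(g)=\bigl(g^{n_i}(c_i(g))-\beta_i(g)\bigr)_{i=1}^k .$$
Let $\Delta\subset\C^k$ be the open polydisc of radius $\rho$, and let $Z$ be the component of $W\cap\Psi^{-1}(\overline\Delta)$ containing $f$. Then $Z$ is compact and
$$W_{l+\max n_i}\subset Z\subset W_{\min n_i}.$$
For the first inclusion, note that on $W_{l+\max n_i}$ the point $g^{n_i}(c_i(g))$ never meets $h_g(\partial Q_i)$.

Rapidly increasing choices of the $n_i$ therefore give nested compact sets $Z$, which shrink to $f$ by Proposition~\ref{prop:isolated}. Once $Z$ misses the boundary of the ball, $Z\cap\Psi^{-1}(\Delta)$ is open in $\Lambda$, and $\Psi$ maps it properly to $\Delta$. The fibres are compact analytic sets, hence finite. By Remmert's theorem the image is an analytic set of dimension at least $k$, so it is all of $\Delta$. Thus $\Psi(g)=0$ for some $g$ as close to $f$ as we like.

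All critical points of $g$ in $J(g)$ are preperiodic, and the others escape or lie in attracting or parabolic basins. If $J(f)$ is connected, none of them escapes. If $k=0$ we simply take $g=f$.

\textbf{Step 2: removing the parabolic cycles.} For connected Julia sets this is due to Ha\"{\i}ssinsky \cite{Ha}. We give a short argument, using perturbations of high degree as in \cite{DH}.

Choose a polynomial $q$ which vanishes on the parabolic cycles of $g$ and on the critical orbits in $J(g)$, and vanishes to order $d+1$ at every critical point. We also require $q'=-g'$ at one point of each parabolic cycle and $q'=0$ at its other points. Let $\chi$ be a smooth function with compact support which equals $1$ on a large disc. For small $\eps>0$ put $g_\eps=g+\eps\chi q$. This quasiregular map has the same critical points as $g$, and the critical orbits in $J(g)$ are unchanged.

At a parabolic point, an iterate of $g$ has the form $w\mapsto w(1-w^\mu+O(w^{\mu+1}))$ in an affine coordinate. Put $u=w^\mu$. The same iterate of $g_\eps$ acts by
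$$u\mapsto u\bigl(1-\mu(\kappa\eps+u)+o(\eps+|u|)\bigr)\qquad(\eps,w\to0),$$
where $\kappa>0$. Consider the set of small $w$ with $|\arg u|\le\pi/4$ or $|u|\le\kappa\eps/2$. On this set $\operatorname{Re}(\kappa\eps+u)$ is comparable to $\eps+|u|$, so $|u|$ is contracted. Where $|u|>\kappa\eps/2$, the argument of $u$ changes by $-\mu\operatorname{Im}u+o(|u|)$, so the set is forward invariant. It is therefore attracted to $w=0$, which is now an attracting point. Each critical orbit of $g$ in the parabolic basin enters the open sector $|\arg u|<\pi/4$ near $w=0$, and this persists for small $\eps$.

Every orbit of $g_\eps$ visits the region where $g_\eps$ is not holomorphic a bounded number of times, and the Beltrami coefficient there is $O(\eps)$. So $g_\eps$ is qc conjugate to a polynomial of degree $d$ which tends to $g$ as $\eps\to0$. This polynomial is subhyperbolic, and its Julia set is connected if $J(g)$ is. It is finitely renormalizable and has no neutral cycle, so the approximation theorem of \cite{KvS} completes the proof.
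\end{proof}

\begin{proof}[Proof of part 2]
Suppose that some neighbourhood of the cubic polynomial $f$ contains no hyperbolic map. By part 1, $f$ has an irrationally neutral cycle. Its multiplier is a non-constant holomorphic function of the polynomial. So there is a path $g_t$, $0\le t\le1$, in the neighbourhood such that $g_0=f$ and the cycle is attracting for $t>0$.

For $t>0$ the map $g_t$ has no escaping critical point, no other non-repelling cycle and no preperiodic critical point in its Julia set. Otherwise $g_t$ or a small perturbation of it would be hyperbolic. In particular all the $J(g_t)$, including $J(f)$, are connected.

The proof of part 1 used only the conclusion of Lemma~\ref{lem:periods}, so this conclusion fails for $g_1$. Thus $g_1$ has a critical point $c$ whose nests for the puzzles $T_j$ of $g_1$ have periods $s_j\to\infty$.

Fix $j_0$ larger than the periods of the cycles in $T_0$, and so large that every ray of $f$ of period greater than $j_0$ lands at a repelling point outside the critical orbits. For $j>j_0$ consider the \emph{ray pieces}, which are cut out by the preimages of an equipotential and of the rays added in passing from $T_{j_0}$ to $T_j$. These rays, their preimages and their landing points move continuously along the whole path, including $t=0$. So the ray pieces of $g_1$ correspond to ray pieces of $f$, with the same inclusions, images and degrees.

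Two points in the same $T_{j_0}$-piece and in different $T_j$-pieces of the same depth are separated by a pair of these preimage rays. Hence the ray nest of $c$ has a period $s$ with $s\,s_{j_0}\ge s_j$. So $f$ has a critical ray nest of period $s$; let $X$ be its impression.

No landing point on the boundary of a ray piece of $f$ is critical or parabolic. So the proof of Lemma~\ref{lem:component} shows that $X$ is a component of $f^{-s}(X)$. Also $X$ contains the immediate basin of any attracting or parabolic point in it. By (Q3), $f$ has a renormalization of period $s\ge s_j/s_{j_0}$. Letting $j\to\infty$, we contradict finite renormalizability.
\end{proof}

\section{Pullback lemmas (Proof of Theorem~\ref{thm:nests})}\label{sec:pullback}

Let $T$ be any puzzle for any polynomial $f$. Call a nest $e$ \emph{tame} if the degree of $f^k\colon P_k(e)\to P_0(\sigma^ke)$ is bounded along some sequence $k\to\infty$.

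We use the standard first entry bound; see for instance \cite{KSS,QY}. If $k\ge0$ is the first time at which $\sigma^ke$ lies in a given piece $Q$ of depth $n$, then
\begin{equation}\label{eq:entry}
\deg\bigl(f^k\colon P_{n+k}(e)\to Q\bigr)\le2^{d-1}.
\end{equation}
Indeed, two nested pieces in this chain would give an earlier entry. So the chain meets each critical point at most once.

\begin{lemma}\label{lem:cycle}
If $\omega(e)$ is a cycle, then $e$ is eventually mapped into it.
\end{lemma}
\begin{proof}
For large $m$ and each $p$ in the cycle, all critical points in $P_m(p)$ lie in $P_{m+1}(p)$. So $P_{m+1}(p)$ is the only component of $f^{-1}(P_m(\sigma p))$ in $P_m(p)$. After replacing $e$ by an iterate, there are $p$ in the cycle and a large $m$ with $P_m(\sigma^ke)=P_m(\sigma^kp)$ for all $k\ge0$. These equalities then hold for $m+1$, and by induction $e=p$.
\end{proof}

Arguments like the next one appear in \cite{QY,RY}.

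\begin{lemma}\label{lem:tame}
If $e$ is not trapped, then either $e$ is tame or $\omega(e)$ is an infinite minimal set containing a critical nest.
\end{lemma}
\begin{proof}
Let $M\subset\omega(e)$ be a minimal set, and let $N_m$ be the set of nests which share their piece of depth $m$ with a nest of $M$. Take $m$ so large that every critical point in such a piece has a nest, and that this nest belongs to $M$.

Suppose that $\omega(e)=M$. If $M$ contains no critical nest, then $P_m(\sigma^ke)$ contains no critical point for large $k$, so $e$ is tame. If $M$ contains a critical nest, it is infinite by Lemma~\ref{lem:cycle}.

Now suppose that $\omega(e)\ne M$. Increase $m$ so that the orbit of $e$ leaves $N_m$ infinitely often. Given $n>m$, let $k$ be the first time with $\sigma^ke\in N_n$, and let $l$ be the first later time with $\sigma^le\notin N_m$. Then $l-k>n-m$.

The piece $P_m(\sigma^le)$ contains no nest of $M$, so neither do its pullbacks $P_{m+l-j}(\sigma^je)$ for $k\le j<l$. Since $\sigma^je\in N_m$ for these $j$, the pullbacks contain no critical point. The one at time $k$ lies in $P_n(\sigma^ke)$. By \eqref{eq:entry}, the degree of $f^{l+m}$ on $P_{l+m}(e)$ is at most $2^{d-1}d^m$. Letting $n\to\infty$ shows that $e$ is tame.
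\end{proof}

\begin{lemma}[Leaving a vertex]\label{lem:vertex}
If $e$ is tame and $z\in X(e)\cap J(f)$ is not a vertex, then $z$ is conical.
\end{lemma}
\begin{proof}
Choose times $k_i\to\infty$ and a piece $Q$ of depth $0$ such that $f^{k_i}\colon P_{k_i}(e)\to Q$ has bounded degree and $y_i=f^{k_i}(z)$ converges to a point $y$. If $y\in Q$ we are done. Otherwise $y\in A$, and $a=f^j(y)$ is periodic for some $j$.

Take $g=f^s$ so that $a$ is a fixed point of $g$ which is repelling or has multiplier $1$. Let $N$ be a small disc around $a$, and let $\varphi$ be the local inverse of $g$. No point of $J(f)$ other than $a$ stays in $N$ forever. So the $g$-orbit of $f^j(y_i)$ leaves $N$ for the first time after $m_i$ steps, where $m_i\to\infty$.

Passing to a subsequence, the exit points converge to some $w\in J(f)\setminus\{a\}$. It is close to $a$, so $w\notin T$. The forward $\varphi$-orbit of $w$ stays in $\overline N$. By linearization, or by the flower theorem for $\varphi$, all the maps $\varphi^m$ are defined and univalent on a disc $D$ around $w$. We may take $D$ disjoint from $T$.

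For large $i$, the map $f^{j+sm_i}$ has degree at most $d^j$ on the component $D_i$ of $f^{-(j+sm_i)}(D)$ containing $y_i$. Since $f(T)\subset T$, the connected set $D_i$ misses $T$, and so $D_i\subset Q$. Hence the pullback of $D$ to $z$ under $f^{k_i+j+sm_i}$ has bounded degree.
\end{proof}

\begin{lemma}\label{lem:periodic}
If $e$ is preperiodic and not trapped, then $X(e)$ is a point.
\end{lemma}
\begin{proof}
We may assume that $e$ has period $s$. For large $n$ the map $f^s\colon P_{n+s}(e)\to P_n(e)$ is univalent. The two pieces differ, for otherwise $X(e)=\overline{P_n(e)}$ would meet $\B$. By the Schwarz lemma, $X(e)$ has at most one periodic point in $P_n(e)$, and this point is repelling. Its other periodic points are among the finitely many vertices on $\partial P_n(e)$. If $X(e)$ were not a point, then by (Q1) some iterate of $f^s$ would fix all these points and all their rays. This contradicts (Q2).
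\end{proof}

\begin{lemma}\label{lem:point}
Let $e$ be tame and not preperiodic. If some nest in $\omega(e)$ is not trapped, then $X(e)$ is a point.
\end{lemma}
\begin{proof}
Choose $n_0$ with two properties. First, a piece of depth at least $n_0$ contains a critical point only if it contains a critical nest. Second, if $c$ is a strictly preperiodic critical nest, then $P_{n_0}(c)$ contains no $\sigma^jc$ with $j\ge1$.

Call a nest $c$ \emph{good} if it has a piece $Q_c$ of depth $n_c\ge n_0$ such that $X(c)\subset Q_c$ and $Q_c$ contains no nest of a critical cycle. By (N2) and (N3), every nest which is not preperiodic is good.

\textbf{Step 1: $\omega(e)$ contains a good nest.} If not, the untrapped nest in $\omega(e)$ is preperiodic, so $\omega(e)$ contains a cycle $M$ which is not critical. By Lemma~\ref{lem:cycle}, $M\ne\omega(e)$. The set $M$ is not relatively open in $\omega(e)$, since otherwise the orbit of $e$ would eventually stay near $M$. So some $p\in M$ is not isolated in $\omega(e)$.

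Take $n\ge n_0$ such that $P_n(p)$ contains no nest of a critical cycle. This piece contains infinitely many nests of $\omega(e)$. By (N3), only finitely many of their impressions meet $\partial P_n(p)$. The others are good, a contradiction.

\textbf{Step 2.} Let $\mathcal C$ consist of one good nest in $\omega(e)$ and of all critical nests which are not preperiodic. Choose $m$ with $P_m(c)\Subset Q_c$ for all $c\in\mathcal C$. Let $k$ be one of the times in the definition of tameness. Let $l\ge k$ be the first time at which $\sigma^le$ lies in $P_m(c)$ for some $c\in\mathcal C$. Consider the pullbacks $P_{n_c+l-j}(\sigma^je)$ of $Q_c$, for $k\le j<l$.
\begin{itemize}
\item They contain no nest of a critical cycle, because $Q_c$ contains none.
\item A strictly preperiodic critical nest lies in at most one of them, by the choice of $n_0$.
\item Those of depth at least $m$ contain no nest of $\mathcal C$, by the choice of $l$.
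\end{itemize}
So at most $m+d$ of them contain a critical point. The pullback at time $k$ lies in $P_0(\sigma^ke)$. Hence $f^l\colon P_{n_c+l}(e)\to Q_c$ has degree bounded independently of $k$, and it maps $X(e)$ into $\overline{P_m(c)}$.

By (Q4), $X(e)$ has bounded hyperbolic diameter in $P_{n_c+l}(e)$. For $z\in\partial X(e)$ the Koebe lemma gives
$$\diam X(e)\le C\dist\bigl(z,\partial P_{n_c+l}(e)\bigr),$$
and the right hand side tends to zero as $k\to\infty$.
\end{proof}

The compact containment in the last lemma is obtained by an argument which \cite{KvS} attributes to Levin.

\begin{lemma}\label{lem:box}
Let $M$ be an infinite minimal set of nests containing a critical nest $c$. There is a non-renormalizable box mapping $F$, whose branches are iterates of $f$, such that $X(e)$ is eventually mapped into $K(F)$ whenever $\omega(e)=M$.
\end{lemma}
\begin{proof}
No nest in $M$ is preperiodic. So by (N2) and (N3), $P=P_m(c)\Subset P_0(c)$ for some $m$. Take a large $r$ such that $\sigma^rc$ lies in $P$, and let $V'=P_{m+r}(c)$, so that $f^r(V')=P$. As $r$ is large, no nest in $V'$ returns to $V'$ in fewer than $m$ steps. Also, if a piece of depth at least $m+r$ contains a nest of $M$, then all critical points in it have their nests in $M$.

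By minimality, the nests of $M$ in $V'$ return to $V'$ in bounded time. So they lie in finitely many first return domains $R_1,\dots,R_q\subset V'$.

Let $R$ be one of these, with return time $t\ge m$, and let $R^+$ be the piece of depth $t$ containing $f^r(R)$. The map $f^t$ sends $R^+$ properly onto $P_0(c)$ and $f^r(R)$ onto $P$, so $f^r(R)\Subset R^+$. Since $t\ge m$, we have $R^+\subset P$. As $f^r\colon V'\to P$ is proper, it follows that $R\Subset V'$.

The critical values of the return map $\bigcup R_i\to V'$ have their nests in $M$, so their orbits stay in $\bigcup R_i$. Choose an analytic Jordan disc $V$ with $\bigcup\overline{R_i}\subset V\Subset V'$, and let $F\colon U\to V$ be the restriction of the return map to the preimage of $V$. This is a box mapping with the same non-escaping set.

A component of $K(F)$ misses all preimages of $T$, so it determines a nest. If the component were periodic and contained a critical point, this nest would be periodic and eventually mapped into $M$. This is impossible, so $F$ is non-renormalizable.

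Finally let $\omega(e)=M$. The nests in $V'$ which lie in no $R_i$ form a compact set disjoint from $M$. So every late visit of $e$ to $V'$ is a visit to $\bigcup R_i$. The impressions along the orbit of $e$ contain no vertex. Hence $X(\sigma^ke)\subset K(F)$ at each such visit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nests}]
At most $d-1$ infinite minimal sets contain a critical nest. Let $F_i$ be their box mappings from Lemma~\ref{lem:box}, and let $e$ be a nest which is not trapped. If $\omega(e)$ is one of these sets, then $X(e)$ is mapped into some $K(F_i)$, and it is a point by (Q5). Otherwise $e$ is tame by Lemma~\ref{lem:tame}. Part 1 then follows from Lemma~\ref{lem:vertex}, and part 2 from Lemmas~\ref{lem:periodic} and~\ref{lem:point}.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AKLS} A. Avila, J. Kahn, M. Lyubich and W. Shen. Combinatorial rigidity for unicritical polynomials. \emph{Ann. of Math.} 170 (2009), 783--797.

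\bibitem{BFMOT} A. Blokh, R. Fokkink, J. Mayer, L. Oversteegen and E. Tymchatyn. Fixed point theorems for plane continua with applications. \emph{Mem. Amer. Math. Soc.} 224 (2013), no. 1053.

\bibitem{BOPT} A. Blokh, L. Oversteegen, R. Ptacek and V. Timorin. Quadratic-like dynamics of cubic polynomials. \emph{Comm. Math. Phys.} 341 (2016), 733--749.

\bibitem{CDKvS} T. Clark, K. Drach, O. Kozlovski and S. van Strien. The dynamics of complex box mappings. \emph{Arnold Math. J.} 8 (2022), 319--410.

\bibitem{DR} A. Dezotti and P. Roesch. On (non-)local-connectivity of some Julia sets. arXiv:1203.2741.

\bibitem{DH} A. Douady and J. H. Hubbard. On the dynamics of polynomial-like mappings. \emph{Ann. Sci. \'Ecole Norm. Sup.} 18 (1985), 287--343.

\bibitem{DS} K. Drach and D. Schleicher. Rigidity of Newton dynamics. \emph{Adv. Math.} 408 (2022), 108591.

\bibitem{DY} K. Drach and J. Yang. Rigidity of bounded-type Siegel polynomials. arXiv:2511.21246.

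\bibitem{GGP} N. Gao, Y. Gao and W. Peng. Rigidity of simple parabolic maps. arXiv:2608.22328.

\bibitem{Ha} P. Ha\"{\i}ssinsky. D\'eformation $J$-\'equivalente de polyn\^omes g\'eom\'etriquement finis. \emph{Fund. Math.} 163 (2000), 131--141.

\bibitem{HK} J. Heinonen and P. Koskela. Definitions of quasiconformality. \emph{Invent. Math.} 120 (1995), 61--79.

\bibitem{Hu} J. H. Hubbard. Local connectivity of Julia sets and bifurcation loci: three theorems of J.-C. Yoccoz. In \emph{Topological Methods in Modern Mathematics}, Publish or Perish, 1993, 467--511.

\bibitem{KL} J. Kahn and M. Lyubich. Local connectivity of Julia sets for unicritical polynomials. \emph{Ann. of Math.} 170 (2009), 413--426.

\bibitem{KSS} O. Kozlovski, W. Shen and S. van Strien. Rigidity for real polynomials. \emph{Ann. of Math.} 165 (2007), 749--841.

\bibitem{KvS} O. Kozlovski and S. van Strien. Local connectivity and quasi-conformal rigidity of non-renormalizable polynomials. \emph{Proc. London Math. Soc.} 99 (2009), 275--296.

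\bibitem{LP} G. Levin and F. Przytycki. External rays to periodic points. \emph{Israel J. Math.} 94 (1996), 29--57.

\bibitem{Mi} J. Milnor. \emph{Dynamics in One Complex Variable}. Third edition, Princeton University Press, 2006.

\bibitem{Na} V. A. Na\u{\i}shul. Topological invariants of analytic and area-preserving mappings and their application to analytic differential equations in $\C^2$ and $\C P^2$. \emph{Trudy Moskov. Mat. Obshch.} 44 (1982), 235--245.

\bibitem{PZ} C. L. Petersen and S. Zakeri. On the Julia set of a typical quadratic polynomial with a Siegel disk. \emph{Ann. of Math.} 159 (2004), 1--52.

\bibitem{QY} W. Qiu and Y. Yin. Proof of the Branner--Hubbard conjecture on Cantor Julia sets. \emph{Sci. China Ser. A} 52 (2009), 45--65.

\bibitem{RY} P. Roesch and Y. Yin. Bounded critical Fatou components are Jordan domains, for polynomials. arXiv:0909.4598.

\bibitem{ST} M. Shishikura and Tan Lei. An alternative proof of Ma\~n\'e's theorem on non-expanding Julia sets. In \emph{The Mandelbrot Set, Theme and Variations}, Cambridge University Press, 2000, 265--279.

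\bibitem{TY} Tan Lei and Y. Yin. Local connectivity of the Julia set for geometrically finite rational maps. \emph{Sci. China Ser. A} 39 (1996), 39--47.

\bibitem{Wh} G. T. Whyburn. \emph{Analytic Topology}. American Mathematical Society, 1942.

\bibitem{YZ} Y. Yin and Y. Zhai. No invariant line fields on Cantor Julia sets. \emph{Forum Math.} 22 (2010), 75--94.

\bibitem{Zh} Y. Zhai. Rigidity for rational maps with Cantor Julia sets. \emph{Sci. China Ser. A} 51 (2008), 79--92.
\end{thebibliography}

\end{document}
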